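\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\title{Light Tails for the Squarefree Sieve of Binary Forms of Degree at Most Ten}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cs}{\mathcal{S}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gb}{\mathfrak{b}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Nm}{Nm}

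\begin{document}

\begin{abstract}
We prove that an integral binary form without repeated factors takes squarefree values with the expected density if its irreducible factors have degree at most ten. Greaves obtained this in 1992 for degree at most six. In the language of Erd\H{o}s sieves, the squarefree sieve of such a form has strong light tails. The main tool is a nested determinant method, in which the congruences on every subvariety that carries many points contribute to a single determinant. We also prove Ara\'ujo's conjecture on infinite sumsets for sieves with strong light tails.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{A1,A2}, Ara\'ujo extended Sarnak's program for the squarefree numbers to the set $\cf_R$ that survives an Erd\H{o}s sieve $R$. The arithmetic content of this theory rests on the hypothesis of light tails, which says that the large moduli remove few elements in total. For the sieves that detect squarefree values of polynomials in one or several variables, studied in Section 6.2 of \cite{A2}, this hypothesis is a classical open problem. Here we verify it for binary forms up to degree ten.

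Let $F\in\Z[X,Y]$ be a non-constant binary form without repeated factors over $\Q$. For a prime $p$ put
$$R^F_p=\{(u,v)\in\Z^2: p^2\mid F(u,v)\},$$
and let $\rho_F(p^2)$ be the number of classes modulo $p^2\Z^2$ in this set. The pairs at which $F$ is squarefree are expected to have density $\prod_p(1-\rho_F(p^2)/p^4)$. Granville \cite{Gra} deduced this from the $abc$ conjecture, and Poonen \cite{Po} extended that deduction to arbitrary polynomials.

Unconditional results depend on the largest degree $d$ of an irreducible factor of $F$. Gouv\^ea and Mazur \cite{GM} treated $d\le3$ in their work on ranks of quadratic twists, and Greaves \cite{Gre} reached $d\le 6$. Filaseta \cite{Fi}, Browning \cite{Br} and Xiao \cite{Xi} later improved the corresponding results for $k$-free values with larger $k$, but for squarefree values we know of no earlier result covering all forms of some degree $d\geq7$. In one variable, cubics are due to Hooley \cite{Ho} and quartics to a recent preprint of OpenAI \cite{OA}. Our main result is the following (see Section \ref{sec:density}).

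\begin{theorem}\label{thm:density}
Let $F$ be as above, and assume that its irreducible factors have degree at most $10$. Then
$$\lim_{N\to\infty}\frac{|\{(u,v)\in\Z^2:|u|,|v|\le N,\ F(u,v)\text{ squarefree}\}|}{4N^2}=\prod_p\left(1-\frac{\rho_F(p^2)}{p^4}\right).$$
If no square of a prime divides all values of $F$, then this product is positive and $R^F$ is an Erd\H{o}s sieve with strong light tails.
\end{theorem}

The difficulty lies with the primes larger than $N$, for which we obtain a power saving (see Section \ref{sec:count}).

\begin{theorem}\label{thm:tail}
Let $F$ be irreducible of degree $d$ with $7\le d\le 10$. There are $O_F(N^{1.999})$ coprime pairs $(u,v)$ with $|u|,|v|\le N$ such that $p^2\mid F(u,v)$ for some prime $p>2N$.
\end{theorem}

A square divisor leads to an equation $\alpha\beta^2=x-\theta y$ in a number field, and so to a rational point on a variety $V$ of dimension $d$. Such factorizations were combined with the determinant method of Bombieri--Pila \cite{BP} and Heath-Brown \cite{HB1} in \cite{HB2}, \cite{Re} and \cite{OA}, the last of which also uses adaptively chosen auxiliary primes. We sort the points by the class of $\beta$ modulo many primes. As the classes shrink they fall into subvarieties, which persist when one prime is exchanged for another. This last observation is adapted from Salberger \cite{Sa}.

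Counting on each subvariety separately loses too much. Our new step is to keep working with one determinant on the original variety, whose rows are chosen in nested blocks lying on the subvarieties. Each block makes the determinant divisible by a power of its own prime, and the Brunn--Minkowski inequality shows that the blocks are large on average. It then remains to bound the degrees of the subvarieties from below, which we do using the primality of $p$ and the action of the Galois group.

Our last result is independent of the others and proves Conjecture 6.5 of \cite{A2} (see Section \ref{sec:sumsets}). The case of the positive squarefree integers is due to van Doorn and Tao \cite{D}.

\begin{theorem}\label{thm:sumsets}
Let $R$ be an Erd\H{o}s sieve over an \'etale $\Q$-algebra $K$ with strong light tails. There is an infinite set $A\subset\co_K$ such that $-A+R$ is again an Erd\H{o}s sieve with strong light tails. In particular, $\cf_R$ contains $A+B$ for some set $B$ of positive density.
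\end{theorem}

Section 2 collects the definitions and the results that we quote. In Section 3 we construct $V$ and bound the degrees of its subvarieties. Section 4 develops the nested determinants and proves Theorem \ref{thm:tail}. The applications to sieves are in Section 5.

\section{Preliminaries and earlier results}

\subsection{Sieves}
Let $K$ be an \'etale $\Q$-algebra, and let $B_N$ be the set of elements of $\co_K$ whose conjugates have absolute value at most $N$. Densities, and the upper density $\overline d$, are taken along $B_N$. For $K=\Q\times\Q$ we have $B_N=[-N,N]^2\cap\Z^2$.

A \emph{sieve} $R$ consists of pairwise coprime ideals $\gb_1,\gb_2,\dots$ of finite index, together with sets $R_i\ne\co_K$, where $R_i$ is a union of classes modulo $\gb_i$. It is \emph{Erd\H{o}s} if the densities of the $R_i$ have a finite sum. It has \emph{strong light tails} if $\overline d(\bigcup_{i>L}R_i)\to0$ as $L\to\infty$. We put $\cf_R=\co_K\setminus\bigcup_iR_i$, and we write $-A+R$ for the collection of the sets $-A+R_i$. The following is contained in Theorems 2.9 and 2.10 of \cite{A2}.

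\begin{theorem}\label{thm:araujo}
Let $R$ be an Erd\H{o}s sieve with strong light tails. Then $\cf_R$ is generic for the Mirsky measure $\nu_R$. For every finite set $A$, the set of $a$ with $a+A\subset\cf_R$ has density $\prod_i(1-\delta_i)$, where $\delta_i$ is the density of $-A+R_i$.
\end{theorem}

For factors of small degree we use the estimate of Greaves \cite{Gre} (see also \cite{He}).

\begin{theorem}\label{thm:greaves}
If $F$ is an irreducible binary form of degree at most $6$, then there are $o(N^2)$ coprime pairs $(u,v)\in B_N$ such that $p^2\mid F(u,v)$ for some prime $p>2N$.
\end{theorem}

\subsection{Varieties and Matroids}
Varieties are projective, irreducible and taken over $\CC$. The degree of a closed set is the sum of the degrees of its components, so that $\deg(W\cap W')\le\deg W\deg W'$ by B\'ezout's inequality. A variety of degree at most $\Delta$ is the zero set of forms of degree $\Delta$. The exponent in the Nullstellensatz is bounded in terms of the degrees of the generators and the number of variables \cite{Ko}.

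We write $h_W$ for the Hilbert function of $W$. If $W$ is a variety of dimension $r$ and degree at least $D$, then for $T\geq D$
\begin{equation}\label{eq:hilbert}
\binom{T+r+1}{r+1}-\binom{T-D+r+1}{r+1}\le h_W(T)\le\deg W\binom{T+r}{r}.
\end{equation}
The lower bound follows by projecting $W$ birationally onto a hypersurface, and the upper bound is Chardin's \cite{Ch}. A subset of $W$ is \emph{$T$-dense} in $W$ if every form of degree $T$ that vanishes on it vanishes on $W$. It is then also $S$-dense for all $S\le T$.

\begin{lemma}\label{lm:matroid}
Two matroids of the same rank on $\{1,\dots,d\}$, both invariant under the same transitive group, have a common basis.
\end{lemma}

\begin{proof}
Let $s$ be the rank. Averaging $|J\cap I|$ over the images $I$ of a basis shows that every set $J$ has rank at least $s|J|/d$ in either matroid. So the rank of $J$ in the first matroid and that of its complement in the second add up to at least $s$. By the matroid intersection theorem \cite{Ed}, this is the condition for a common independent set of size $s$ to exist.
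\end{proof}

\section{The Variety of Square Divisors}

In Sections 3 and 4 the form $F$ is irreducible of degree $d$ with $7\le d\le10$, and $N$ is large. Implied constants may depend on $F$.

\subsection{From Square Divisors to Rational Points}
Let $c=F(1,0)$. There is an algebraic integer $\theta$, with conjugates $\theta_1,\dots,\theta_d$, such that $c^{d-1}F(X,Y)=\Nm(cX-\theta Y)$. Put $K=\Q(\theta)$. An element $\beta\in K\otimes\CC$ has \emph{conjugates} $\beta_1,\dots,\beta_d$, given by the embeddings of $K$, and \emph{coordinates} with respect to a fixed integral basis. Rationality and reduction modulo primes refer to the coordinates.

Let $V^\circ\subset\PP^{d-1}\times\PP^{d-1}$ be the set of points $([\alpha],[\beta])$ with all $\alpha_i,\beta_i$ non-zero and
\begin{equation}\label{eq:V}
\alpha_i\beta_i^2=x-\theta_iy\qquad(1\le i\le d)
\end{equation}
for some $x,y$. It is parametrized by $([\beta],[x:y])$, so its closure $V$ is a variety of dimension $d$. Let $H_1,H_2$ be the hyperplane classes of the two factors. We embed $V$ by $H=H_1+2H_2$, so a \emph{form of degree $T$} is a form of bidegree $(T,2T)$. On $V$, both $x$ and $y$ are forms of degree one with rational coefficients.

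\begin{lemma}\label{lm:points}
The pairs of Theorem \ref{thm:tail} with $v>0$ are in bijection with a set $\cs\subset V^\circ$ whose points have representatives $(\alpha,\beta)\in\co_K^2$ with $x,y\in\Z$, $y\ne0$, and the following properties.
\begin{enumerate}
\item The coordinates of $\beta$ are $O(N^{1/2})$, and the monomials of bidegree $(1,2)$ in the coordinates of $(\alpha,\beta)$ are $O(N)$.
\item Distinct points have distinct $[\beta]$ and distinct $x/y$.
\item Each point has a prime $p>2N$, shared by at most $d$ points, such that $\Nm\beta/p$ is a bounded non-zero integer and $p$ does not divide $E(\beta)=\sum_i\prod_{k\ne i}\beta_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each pair choose a prime $p>2N$ with $p^2\mid F(u,v)$, so that $p\ll N^{d/2}$. This prime divides neither $cv$ nor the discriminant of $\theta$. Hence exactly one prime $\gp$ above $p$ divides $cu-\theta v$. It is unramified of norm $p$, and $\gp^2\mid cu-\theta v$. If two pairs have the same $\gp$, then $p^2\mid uv'-u'v$, which forces them to be equal.

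By the finiteness of the class group and the unit theorem, we can write $\gp\mathfrak c=(\beta)$ with $\mathfrak c$ in a fixed finite set of integral ideals and $|\beta_i|\asymp p^{1/d}$ for all $i$. Let $h$ be a fixed positive integer divisible by every $\mathfrak c^2$. Put $x=hcu$, $y=hv$ and $\alpha=(x-\theta y)/\beta^2\in\co_K$. Then $|\alpha_i|\ll Np^{-2/d}$, which gives (1). Multiplication by a rational number shifts all valuations above $p$ by the same amount, so $[\beta]$ determines $\gp$. This gives (2). Finally, exactly one conjugate of $\beta$ vanishes modulo a given prime above $p$ in the Galois closure, which gives (3).
\end{proof}

\begin{definition}
Let $Z\subset V$ be a variety of dimension $r\geq1$ that meets $V^\circ$. Let $Y$ be its image under $[\beta]$, and let $j=\dim Y$. We call $(r,j)$ the type of $Z$. We say that $Z$ is a cylinder if $r=j+1$ and a multisection if $r=j$. We say that $Z$ is relevant if it is defined over $\Q$, the function $x/y$ is non-constant on it, and for each $i$ there is a point of $Y$ at which $\beta_i$ is the only vanishing conjugate.
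\end{definition}

There are no other possibilities for $r$. A cylinder contains every point of $V^\circ$ above $Y$, and a relevant variety has $1\le j\le d-1$.

\begin{lemma}\label{lm:relevant}
Let $Z\subset V$ be a variety of positive dimension and degree at most $\Delta$. If $T$ is large in terms of $\Delta$ and $Z\cap\cs$ is $T$-dense in $Z$, then $Z$ is relevant.
\end{lemma}

\begin{proof}
The forms of degree $T$ vanishing on $Z$ are determined by rational linear conditions, so $Z$ is defined over $\Q$. Also $|Z\cap\cs|>T$, so $x/y$ is non-constant. The Galois group permutes the $\beta_i$ transitively. Therefore, if the last condition in the definition fails, it fails for every $i$, and $E$ vanishes on $Y\cap\{\Nm\beta=0\}$. By the Nullstellensatz, $E^k=G\cdot\Nm$ on $Y$ for some form $G$ and some $k=O_\Delta(1)$.

For each point of $Z\cap\cs$ consider the vector of monomials of degree $\deg G$ in the coordinates of $\beta$. Choose $\beta^{(1)},\dots,\beta^{(s)}$ giving a basis for the span of these vectors. By Cramer's rule there is a non-zero integer $c_0$, of size at most $N^{O_\Delta(1)}$, such that at every point of $Z\cap\cs$ the number $c_0G(\beta)$ is an integer combination of the $G(\beta^{(t)})$. As $G=E^k/\Nm$, Lemma \ref{lm:points}(3) shows that the prime of this point divides $c_0\prod_t\Nm\beta^{(t)}$. This integer has $O_\Delta(1)$ prime factors larger than $2N$. So $|Z\cap\cs|=O_\Delta(1)$, which is impossible for large $T$.
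\end{proof}

\subsection{Degrees of Relevant Varieties}

\begin{proposition}\label{prop:cyl}
A relevant cylinder of type $(j+1,j)$ has degree at least
$$D(j+1,j):=2^{j-1}(d-j+1)\binom{2j}{j}.$$
\end{proposition}

\begin{proof}
For $I\subset\{1,\dots,d\}$, let $\mathcal A_I(S)$ be the set of $z\in\Z^I$ whose entries sum to zero and whose positive entries sum to at most $S$. Let $f_I(S)$ be the dimension of the span of the functions $\beta^z$ on $Y$ with $z\in\mathcal A_I(S)$. If $|I|=j+1$, then sorting by the number $k$ of positive entries gives
$$|\mathcal A_I(S)|\sim\sum_k\binom{j+1}{k}\binom{j-1}{k-1}\frac{S^j}{j!}=\binom{2j}{j}\frac{S^j}{j!}.$$
Choose a set $I_0$ of $j+1$ conjugates that are algebraically independent on the cone over $Y$. Then $f_{I_0}(S)=|\mathcal A_{I_0}(S)|$.

Now let $I\supset I_0$ and $i\notin I$. Project the cone over $Y$ to the conjugates in $I\cup\{i\}$ and take the closure. The result has dimension $j+1$ and contains a point at which only $\beta_i$ vanishes. Let $W$ be a component of its section $\beta_i=0$ through this point. Choose a set $I'\subset I$ of $j$ conjugates that are algebraically independent on $W$.

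The functions $\beta^z$ with $z\in\mathcal A_{I'\cup\{i\}}(S)$ and $z_i<0$ are linearly independent modulo the span counted by $f_I(S)$. Indeed, suppose that $\beta_i^{-k}$, with $k\geq1$, is the lowest power of $\beta_i$ in a relation. Multiplying by $\beta_i^k$ and restricting to $W$ gives a relation among distinct monomials in the conjugates from $I'$, which is impossible. By the symmetry $z\mapsto-z$, we have found $(\frac12-o(1))|\mathcal A_{I_0}(S)|$ new functions. Adding the $d-j-1$ indices outside $I_0$ one at a time, we get
$$f_{\{1,\dots,d\}}(S)\geq\left(\frac{d-j+1}{2}-o(1)\right)\binom{2j}{j}\frac{S^j}{j!}.$$

The section $y=0$ of the cylinder $Z$ contains the points $([\beta^{-2}],[\beta])$ with $[\beta]\in Y$ and $\Nm\beta\neq0$. At these points the monomial $\alpha^a\beta^b$ equals $\beta^{b-2a}$. Every $z\in\mathcal A_{\{1,\dots,d\}}(2T-d)$ can be written as $b-2a$ with $a,b\geq0$, $\sum a_i=T$ and $\sum b_i=2T$. Hence
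$$h_Z(T)-h_Z(T-1)\geq f_{\{1,\dots,d\}}(2T-d).$$
The left side is asymptotic to $(\deg Z)T^j/j!$, and the result follows.
\end{proof}

\begin{proposition}\label{prop:multi}
A relevant multisection of type $(j,j)$ has degree at least $D(j,j)$, where
$$D(j,j):=3\cdot2^{j-1}\binom{2j-1}{j}\quad(3\le j\le5),\qquad D(j,j):=2^{j}\binom{2j-1}{j}\quad(j\geq6),$$
and $(D(1,1),D(2,2))$ is $(6,22)$ if $d=10$ and $(5,18)$ if $d\le9$.
\end{proposition}

\begin{proof}
Call the multisection $Z$. Let $I$ be a set of $j+1$ indices such that the $\beta_i$ with $i\in I$ are algebraically independent on the cone over $Y$. Define $V_I\subset\PP^j\times\PP^j$ in the same way as $V$, using only these indices. The projection maps $Z$ generically finitely, say with degree $e$, onto a hypersurface $Z'$ of $V_I$. General hyperplanes cut $Z'$ in points whose preimages are isolated in the corresponding section of $Z$. Therefore
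\begin{equation}\label{eq:proj}
\mu_k:=H_1^kH_2^{j-k}\cdot Z\ \geq\ e\,H_1^kH_2^{j-k}\cdot Z'\qquad(0\le k\le j).
\end{equation}

\emph{The class of $Z'$.} Let $\mathcal R$ be the subring of $\mathcal R'=\CC[x,y,\beta_i^{\pm1}:i\in I]$ generated by the $\beta_i$ and the $\alpha_i=(x-\theta_iy)/\beta_i^2$. This is the bigraded coordinate ring of $V_I$. It is a free $\CC[x,y]$-module on the monomials in the $\alpha_i,\beta_i$ that are divisible by no $\alpha_i\beta_i^2$. Let $\nu_i$ be the monomial valuation that gives weight $2$ to $x-\theta_iy$, weight $1$ to $\beta_i$, and weight $0$ to $y$ and the other $\beta_k$. The description of $\mathcal R$ as a free module shows that it consists of the elements of $\mathcal R'$ on which all $\nu_i$ are non-negative.

The ideal of $Z'$ in the factorial ring $\mathcal R'$ has a single generator $G$. After multiplying by a monomial in the $\beta_i^{\pm1}$, we may assume that $\nu_i(G)=0$ for all $i$. Then $G$ generates the ideal of $Z'$ in $\mathcal R$. If $(a,b)$ is its bidegree, the Hilbert series of $Z'$ is
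$$\frac{(1-\xi_1\xi_2^2)^{j-1}(1-\xi_1^a\xi_2^b)}{(1-\xi_1)^{j+1}(1-\xi_2)^{j+1}}.$$
This is the series of a complete intersection, so $Z'$ has class $H^{j-1}(aH_1+bH_2)$. By \eqref{eq:proj},
\begin{equation}\label{eq:ab}
\deg Z\geq e\,(2a+b)\,2^{j-1}\binom{2j-1}{j}.
\end{equation}
Our choice of $I$ gives $a\geq1$. We also have $b\geq1$ if the $\alpha_i$ with $i\in I$ are algebraically independent on the cone over the image of $Z$ under $[\alpha]$.

\emph{The choice of $I$.} Suppose first that $[\alpha]$ is not generically finite on $Z$. A fibre of $[\alpha]$ on $V^\circ$ is given by
$$\left(\frac{\beta_i}{\beta_1}\right)^2=\frac{\alpha_1}{\alpha_i}\cdot\frac{x-\theta_iy}{x-\theta_1y}\qquad(2\le i\le d),$$
and is an irreducible curve by Kummer theory. So $Z\cap V^\circ$ is a union of fibres, and $Z$ is invariant under all sign changes of the $\beta_i$. Hence $e\geq2^{d-j-1}$. Now \eqref{eq:ab} gives $\deg Z\geq2^{d-1}\binom{2j-1}{j}$, which is at least $D(j,j)$ in every case.

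Otherwise, algebraic independence of the $\alpha_i$ and of the $\beta_i$ define two matroids of rank $j+1$. Both are invariant under the Galois group, because $Z$ is defined over $\Q$. By Lemma \ref{lm:matroid} we may take $I$ to be a common basis. Then $a,b\geq1$, and \eqref{eq:ab} proves the proposition for $j\geq3$. It also gives $\deg Z\geq18$ for $j=2$.

\emph{Curves and surfaces.} Let $C\subset V$ be a rational curve on which $x/y$ is non-constant, and suppose that each $\beta_i$ has a zero on $C$ which it shares with no other conjugate. Parametrize $C$ birationally, so that $x$ and $y$ become binary forms of degree $\deg C$. Their Jacobian is non-zero of degree $2\deg C-2$. By \eqref{eq:V} it vanishes at each of the $d$ zeros, so
\begin{equation}\label{eq:mason}
\deg C\geq d/2+1.
\end{equation}

Let $j=1$. Then $\mu_0,\mu_1\geq1$ and $\deg Z=2\mu_0+\mu_1$. If $\mu_0,\mu_1\geq2$, the degree is at least $6$. If one of them equals $1$, then $Z$ is rational and \eqref{eq:mason} applies.

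Let $j=2$ and $d=10$. The class of $Z'$ is $aH_1^2+(2a+b)H_1H_2+2bH_2^2$, so $\mu_0\geq1$, $\mu_1\geq3$ and $\mu_2\geq2$. Since $\deg Z=4\mu_0+4\mu_1+\mu_2$, we are done if $\mu_0\geq2$. If $\mu_0=1$, then $Y$ is a plane and $Z\to Y$ is birational. By relevance, the $\beta_i$ define $d$ distinct lines in $Y$. So \eqref{eq:mason} applies to the preimage of a general line, which has degree $\mu_1+2$. This gives $\mu_1\geq4$, and again $\deg Z\geq22$.
\end{proof}

To each type $(r,j)$ with $j\geq1$ we attach the constants
\begin{equation}\label{eq:gamma}
\gamma(r,j)=\frac{j}{j+1}\left(\frac{j!\,D(r,j)}{r!}\right)^{1/j},\qquad g(r,j)=\gamma(r,j)\left(\frac{r+1}{d+1}\right)^{r/j}.
\end{equation}
The first will measure the effect of a congruence on a determinant whose rows lie on one variety of this type. The second will do the same for a determinant made of many such blocks.

\section{Nested Determinants}

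The \emph{row} of a point of $\cs$ is the integer vector of all monomials of degree $T$ in the coordinates of $(\alpha,\beta)$. By Lemma \ref{lm:points}, every non-zero $m\times m$ minor $\Theta$ of a matrix of rows satisfies
\begin{equation}\label{eq:upper}
\log|\Theta|\le mT\log N+O_T(1).
\end{equation}

\subsection{Divisibility of a Block}
The following is a variant of the $p$-adic estimate in \cite{HB1}. For cylinders it requires no congruence on $x/y$.

\begin{lemma}\label{lm:local}
Let $Z$, $\Delta$ and $T$ be as in Lemma \ref{lm:relevant}, and let $Z$ have type $(r,j)$. There is a function $J_Z:Z\cap\cs\to\Z$ with $|J_Z|\le N^{O_\Delta(1)}$, whose zeros lie in a proper closed subset of $Z$ of degree $O_\Delta(1)$, such that the following holds for every prime $q$.
\begin{enumerate}
\item The points with $q\nmid J_Z$ give $O_\Delta(q^j)$ values of $[\beta]$ modulo $q$. If $r=j$, each of these occurs with $O_\Delta(1)$ values of $x/y$ modulo $q$.
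\item Call a set of points with $q\nmid J_Z$ a $q$-cluster on $Z$ if $[\beta]$, and also $x/y$ when $r=j$, is constant modulo $q$ on it. Take $m$ points of a $q$-cluster and write $m=D(r,j)(\tau T)^r/r!$. Then every $m\times m$ minor of their rows has $q$-adic valuation at least
$$\bigl(\gamma(r,j)\,\tau^{r/j}(T-1)-j\bigr)m.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Order the coordinates $b_0,\dots,b_{d-1}$ of $\beta$ so that $b_0,\dots,b_j$ are algebraically independent on the cone over $Y$. Put $\zeta_k=b_k/b_0$ for $k<d$, and $\zeta_d=x/y$. Call $k$ dependent if $j<k<d$, or if $k=d$ and $r=j$. For each dependent $k$, let $G_k(\zeta_1,\dots,\zeta_j,\zeta_k)$ be the irreducible polynomial that vanishes on $Z$. Its degree is $O_\Delta(1)$. By $T$-density, it is up to scalars the only polynomial of at most that degree vanishing at the points of $Z\cap\cs$ with $b_0\neq0$. By Cramer's rule we may take its coefficients to be integers of size at most $N^{O_\Delta(1)}$. Put
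$$J_Z=(b_0y)^s\Nm(\beta)\prod_k\frac{\partial G_k}{\partial\zeta_k},$$
where $s=O_\Delta(1)$ exceeds the degree of the product. No factor vanishes identically on $Z$. If $q\nmid J_Z$, then all $\zeta_k$ lie in $\Z_q$ and each dependent $\zeta_k$ is a simple root of $G_k$ modulo $q$. This proves (1).

Now consider a $q$-cluster, and let $z\in(q\Z_q)^j$ be the difference between $(\zeta_1,\dots,\zeta_j)$ and its value at one fixed point of the cluster. By Hensel's lemma, the dependent $\zeta_k$ are given on the cluster by series in $\Z_q[[z]]$. Moreover $\Nm(\beta/b_0)$ is a unit of this ring. The value of a monomial of degree $T$ at $(\alpha,\beta)$ is $y^T$ times its value at
$$\bigl((\zeta_d-\theta)(\beta/b_0)^{-2},\ \beta/b_0\bigr).$$
So, after dividing each row by the unit $y^T$, every column is a series with coefficients in $\Z_q$ in the functions $z^{\mathbf i}\zeta_d^{\,t}$ with $0\le t<\kappa$. Here $\kappa=T+1$ for a cylinder and $\kappa=1$ for a multisection.

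When the minor is expanded by multilinearity, only terms with distinct pairs $(\mathbf i,t)$ survive. At most $\kappa(\sigma+j)^j/j!$ pairs have $|\mathbf i|\le\sigma$, so the $k$-th smallest value of $|\mathbf i|$ is at least $(j!\,k/\kappa)^{1/j}-j$. Summing over $k\le m$, the valuation is at least
$$\left(\frac{j}{j+1}\left(\frac{j!\,m}{\kappa}\right)^{1/j}-j\right)m.$$
Since $(T^r/\kappa)^{1/j}\geq T-1$, this proves (2).
\end{proof}

\subsection{Sizes of the Blocks}
We next show that subvarieties which fill a larger variety impose many new conditions on average, in whatever order they are listed. The proof uses a valuation as in the theory of Newton--Okounkov bodies \cite{KK}, together with the discrete form of the Brunn--Minkowski inequality from \cite{GT}.

\begin{lemma}\label{lm:blocks}
Let $W$ be a variety of dimension $n$ and degree at most $\Delta$. Let $W_1,\dots,W_k\subset W$ be varieties of dimension $r\geq1$ and degree at least $D$, whose union is $T$-dense in $W$. Define $m_i$ and $\tau_i\geq0$ by
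$$m_i=h_{W_1\cup\dots\cup W_i}(T)-h_{W_1\cup\dots\cup W_{i-1}}(T)=D(\tau_iT)^r/r!.$$
If $0<\eps<1/2$ and $T$ is large in terms of $n,D,\Delta,\eps$, then
$$\sum_im_i\tau_i\geq(1-2\eps)\frac{r+1}{n+1}\,h_W(T).$$
\end{lemma}

\begin{proof}
Let $U_i(S)$ be the space of restrictions to $W_i$ of the forms of degree $S$ that vanish on $W_1,\dots,W_{i-1}$. Write $\dim U_i(S)=D\rho_i(S)^r/r!$. Then $\rho_i(T)=\tau_iT$, and $\sum_i\dim U_i(S)=h_W(S)$ for all $S\le T$.

Choose a smooth point of $W_i$ and linear forms $\ell_0,\dots,\ell_r$, with $\ell_0$ non-zero there, such that the $\ell_t/\ell_0$ with $t\geq1$ are local coordinates. For a form $G$ of degree $S$ that is non-zero on $W_i$, let $\nu(G)\in\Z^r$ be the lexicographically least exponent in the expansion of $G/\ell_0^S$. The map $\nu$ takes products to sums. The number of its values on a space of forms on $W_i$ equals the dimension of that space, and its values on forms of degree $r$ include $\{0,1\}^r$. For finite non-empty sets $A,A'\subset\Z^r$, the Brunn--Minkowski inequality for $A+[0,1]^r$ and $A'+[0,1]^r$ reads
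$$|A+A'+\{0,1\}^r|^{1/r}\geq|A|^{1/r}+|A'|^{1/r}.$$
Multiplying $U_i(S)$ by forms of degrees $S_0-r$ and $r$, we deduce that if $U_i(S)\ne0$ then
$$(\dim U_i(S+S_0))^{1/r}\geq(\dim U_i(S))^{1/r}+h_{W_i}(S_0-r)^{1/r}.$$
By \eqref{eq:hilbert} we can fix $S_0$, in terms of $r,D,\eps$, so that this gives $\rho_i(S+S_0)\geq\rho_i(S)+(1-\eps)S_0$.

Put $\Phi(S)=(D/r!)\sum_i\rho_i(S)^{r+1}$. By convexity, for $S\le T$,
$$\Phi(S+S_0)\geq\Phi(S)+(r+1)(1-\eps)S_0\,h_W(S).$$
We sum this over the non-negative values $S=T-S_0,T-2S_0,\dots$. By \eqref{eq:hilbert}, we have $h_W(S)=(\deg W)S^n/n!+O_{n,\Delta}((S+1)^{n-1})$. It follows that $\Phi(T)\geq(1-2\eps)\frac{r+1}{n+1}Th_W(T)$ for large $T$. Since $\Phi(T)=T\sum_im_i\tau_i$, this is the claim.
\end{proof}

\subsection{A Tree of Subvarieties}
Fix a large integer $M$ and put $\eps=2/M$. Let $\mathcal Q$ be the set of primes in $(N^\eps,2N^\eps]$. None of these divides $\Nm\beta$ at a point of $\cs$, so $[\beta]$ can be reduced modulo each of them. For every $\Delta$, fix $T(\Delta)\geq M$ so large that Lemmas \ref{lm:relevant}, \ref{lm:local} and \ref{lm:blocks} apply for all $n\le d$ and all the numbers $D=D(r,j)$. We also require that the lower bound in \eqref{eq:hilbert} is at least $D((1-\eps)T)^r/r!$ for these $D$ and $r$.

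\begin{proposition}\label{prop:tree}
Let $N$ be large in terms of $M$, and let $\cs$ be non-empty. There are an integer $\Delta=O_M(1)$, a set $\cl\subset\{1,\dots,M\}$, types $(r_l,j_l)$ for $l\in\cl$, and a finite rooted tree with levels $0,\dots,M$, with the following properties for $T=T(\Delta)$.
\begin{enumerate}
\item Each node $w$ carries a variety $Z_w\subset V$ of degree at most $\Delta$, contained in that of its parent, and a set $\cs_w\subset\cs\cap Z_w$ that is $T$-dense in $Z_w$. At level $M$ the set $\cs_w$ is a single point. At the other levels it is the union of the sets of the children of $w$.
\item Each node other than the root carries a prime $q_w\in\mathcal Q$, and the primes along any branch are distinct.
\item If $w$ has level $l\in\cl$, then $Z_w$ is relevant of type $(r_l,j_l)$ and $\cs_w$ is a $q_w$-cluster on $Z_w$. Moreover, $\cs_w$ is a $q$-cluster on $Z_w$ for at least $l-\sqrt M$ of the primes $q$ on the path from the root to $w$.
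\item We have $\log|\cs|/\log N\le\eps\sum_{l\in\cl}j_l+O(\sqrt\eps)$, with an absolute implied constant.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $P\in\cs$ and $q_1,\dots,q_M\in\mathcal Q$ uniformly and independently. Write $[l]=\{1,\dots,l\}$. For $A\subset[M]$, let $C_A$ be the set of points of $\cs$ with the same $[\beta]$ as $P$ modulo $q_i$ for all $i\in A$. Given the primes and $C_A$, the point $P$ is uniform in $C_A$. Let $\delta>0$ be small in terms of $M$. Let $\Psi$ be a function, independent of $N$, that grows fast in terms of $M$ and $T(\cdot)$.

\emph{Step 1: a variety through $P$.} For a non-empty set $C\subset\cs$ and $0\le r\le d$, let $f_r(C,\Delta)$ be the largest proportion of $C$ contained in a closed subset of $V$ of dimension at most $r$ and degree at most $\Delta$. The sum $\sum_{A,r}\mathbb E f_r(C_A,\Delta)$ is non-decreasing in $\Delta$ and is at most $2^M(d+1)$. By the pigeonhole principle, there is some $\Delta$ with $\deg V\le\Delta=O_M(1)$ such that the sum grows by at most $\delta$ when $\Delta$ is replaced by $\Delta+\Psi(\Delta)$.

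For every $C$, fix closed sets $W_r(C)$ attaining $f_r(C,\Delta)$, with $W_d(C)=V$. Let $\mathcal Z(C)$ be the set of all their components, of which there are at most $(d+1)\Delta$. For $P\in C$, take the least $r$ with $P\in W_r(C)$ and fix a component $Z(P,C)$ of $W_r(C)$ through $P$. Put $Z_A=Z(P,C_A)$. These varieties have the following property.

\smallskip
$(*)$ \emph{Suppose that to each $Z\in\mathcal Z(C_A)$ we assign a closed set $Z^\flat\subsetneq Z$, depending only on $Z$, $A$, $C_A$ and the primes. Suppose that for each $A$ the degrees of these sets add up to at most $\Psi(\Delta)$. Then the probability that $P\in(Z_A)^\flat$ for some $A$ is at most $\delta$.}
\smallskip

Indeed, let $W'_{r-1}$ be the union of the $Z^\flat$ over the components $Z$ of $W_r(C_A)$. Its dimension is at most $r-1$. If $P\in(Z_A)^\flat$, then $P\in W'_{r-1}\setminus W_{r-1}(C_A)$ for some $r\geq1$. The proportion of $C_A$ in this set is at most $f_{r-1}(C_A,\Delta+\Psi(\Delta))-f_{r-1}(C_A,\Delta)$. Summing over $r$ and $A$ proves $(*)$.

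\emph{Step 2: good reduction.} Let $\mathcal E$ be the event that the primes are distinct and that the following hold for every $A$.
\begin{itemize}
\item[(a)] The set $Z_A\cap\cs$ is $T$-dense in $Z_A$.
\item[(b)] We have $Z_A\subset Z_{A'}$ for all $A'\subset A$.
\item[(c)] If $\dim Z_A>0$, then $J_{Z_A}(P)\ne0$ and $q_i\nmid J_{Z_A}(P)$ for all $i\notin A$.
\end{itemize}
To estimate its probability we apply $(*)$. If $Z\cap\cs$ is not $T$-dense in $Z$, we put into $Z^\flat$ a proper section of $Z$ by a form of degree $T$ that contains $Z\cap\cs$. If it is $T$-dense and $\dim Z>0$, we put in the closed set of Lemma \ref{lm:local}. We also put in $Z\cap Z'$ for every $A'\subset A$ and every $Z'\in\mathcal Z(C_{A'})$ that does not contain $Z$. This takes care of all conditions except those on the primes. For $i\notin A$, the prime $q_i$ is independent of $(P,Z_A)$, and a non-zero value of $J_{Z_A}$ has $O_M(1)$ factors in $\mathcal Q$. Hence $\mathcal E$ has probability at least $1-\delta-o(1)$ as $N\to\infty$.

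Write $Z_l=Z_{[l]}$ and $C_l=C_{[l]}$. For $1\le i\le l$, call the pair $(l,i)$ \emph{stable} if $Z_{[l]\setminus\{i\}}=Z_l$. By (c), on $\mathcal E$ we then have $q_i\nmid J_{Z_l}(P)$ whenever $\dim Z_l>0$. By (b), on $\mathcal E$ at most $d$ of the pairs $(l,l)$ are unstable. The event $\mathcal E$ is invariant under permutations of the primes, so the probability that $\mathcal E$ holds and $(l,i)$ is unstable does not depend on $i$. The expected number of unstable pairs, counted only on $\mathcal E$, is therefore at most $dM$. So with probability at least $1/2$, the event $\mathcal E$ holds and at most $4dM$ pairs are unstable.

There is thus a subevent $\cg$, of probability at least some $c(M)>0$ independent of $\delta$ and $\Delta$, on which the set of unstable pairs and the types $(r_l,j_l)$ of the $Z_l$ are constant. Here a point has type $(0,0)$. Let $\cl$ be the set of $l\in[M]$ such that $r_l>0$, the pair $(l,l)$ is stable, and at most $\sqrt M$ pairs $(l,i)$ are unstable. Only $O(\sqrt M)$ levels with $r_l>0$ lie outside $\cl$.

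\emph{Step 3: counting.} Fix a choice of the primes for which at least $c(M)|\cs|$ points $P$ give outcomes in $\cg$. Given $C_l$, there are $O_M(1)$ choices for $Z_l$. By (c) and Lemma \ref{lm:local}(1), there are then $O_M(N^{\eps j_l})$ choices for $C_{l+1}$. The set $C_M$ is a single point. Indeed, the $2\times2$ minors formed from two of its vectors $\beta$ are $O(N)$ and are divisible by $q_1\cdots q_M>N^2$, so Lemma \ref{lm:points}(2) applies. Hence $|\cs|\ll_MN^{\eps(j_0+\dots+j_{M-1})}$, which gives (4).

\emph{Step 4: the tree.} The \emph{label of level $l$} of an outcome in $\cg$ consists of the primes $q_1,\dots,q_l$, the set $C_l$, the varieties $Z_0,\dots,Z_l$, and the residues of $x/y$ modulo $q_i$ for all stable pairs $(k,i)$ with $k\le l$ and $r_k=j_k>0$. It determines the labels of lower level. By Lemma \ref{lm:local}(1), there are $O_{M,\Delta}(1)$ labels with given primes and given $C_l$.

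We now prune $\cg$, working through $l=M,M-1,\dots,0$ in turn. For each label $w$ of level $l$, let $Z_w$ be its variety $Z_l$, and let $\cs_w$ be the set of points $P$ that occur in the remaining outcomes with label $w$. If $\cs_w$ is not $T$-dense in $Z_w$, we delete all outcomes with this label. Such a set $\cs_w$ lies in a proper closed subset of $Z_w$ of degree at most $T\Delta$. So by $(*)$ each round deletes probability at most $\delta$. We take $\delta<c(M)/(M+1)$, and then some outcome survives.

Take its label of level $0$ as the root, and the surviving labels that extend it as the nodes. Put $q_w=q_l$ at level $l$. If a label $w$ survives, then no outcome with this label is deleted after its own round, since that would delete them all. Hence $\cs_w$ is $T$-dense in $Z_w$ and is the union of the sets of its children. The rest of (1), (2) and (3) follows from the definitions of $\mathcal E$, $\cl$ and the labels, together with Lemma \ref{lm:relevant}.
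\end{proof}

\begin{proposition}\label{prop:ineq}
In the situation of Proposition \ref{prop:tree}, we have
\begin{align}
\eps l&\le\frac{1}{\gamma(r_l,j_l)}+O(\sqrt\eps)\qquad(l\in\cl),\label{eq:life}\\
\eps\sum_{l\in\cl}g(r_l,j_l)&\le1+O(\eps),\label{eq:nested}
\end{align}
with absolute implied constants.
\end{proposition}

\begin{proof}
Let $w$ be a node of level $l\in\cl$. Since $\cs_w$ is $T$-dense in $Z_w$, it contains $m=h_{Z_w}(T)$ points with independent rows. Choose a non-zero $m\times m$ minor of these rows. By \eqref{eq:hilbert} and Propositions \ref{prop:cyl} and \ref{prop:multi}, we have $\tau\geq1-\eps$ in Lemma \ref{lm:local}(2). That lemma applies to at least $l-\sqrt M$ distinct primes larger than $N^\eps$. Comparing with \eqref{eq:upper} and using $T\geq M$, we get
$$\eps(l-\sqrt M)\bigl(\gamma(r_l,j_l)-O(\eps)\bigr)\le1+\eps.$$
This is \eqref{eq:life}.

For \eqref{eq:nested}, let $W$ be the variety at the root and put $m=h_W(T)$. List the leaves in depth-first order, and keep a leaf whenever its row is independent of the earlier rows. We keep exactly $m$ rows. Let $\Theta$ be a non-zero $m\times m$ minor of them.

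Fix $l\in\cl$, with type $(r,j)$, and let $w_1,w_2,\dots$ be the nodes of level $l$ in order. Each $\cs_{w_i}$ is $T$-dense in $Z_{w_i}$. So the number of rows kept below $w_i$ is the number $m_i$ of Lemma \ref{lm:blocks} for the varieties $W_i=Z_{w_i}$. We apply that lemma with $D=D(r,j)$ and $n=\dim W\le d$. As $\sum_im_i=m$ and $r\geq j$, Jensen's inequality gives
$$\sum_im_i\tau_i^{r/j}\geq\left((1-2\eps)\frac{r+1}{d+1}\right)^{r/j}m.$$
By Lemma \ref{lm:local}(2), all maximal minors of the block of rows below $w_i$ are divisible by a power $q_{w_i}^{e(w_i)}$, where the exponents $e(w_i)\geq0$ satisfy
$$\sum_ie(w_i)\geq\bigl(g(r,j)-O(\eps)\bigr)mT.$$

Two nodes with the same prime never lie on the same branch, so their blocks are disjoint. Laplace expansion along these blocks, for one prime at a time, shows that $\Theta$ is divisible by the product of $q_w^{e(w)}$ over all nodes $w$ with level in $\cl$. Therefore
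$$\log|\Theta|\geq mT\,\eps\log N\sum_{l\in\cl}\bigl(g(r_l,j_l)-O(\eps)\bigr).$$
Since $\eps|\cl|\le2$, comparison with \eqref{eq:upper} proves \eqref{eq:nested}.
\end{proof}

\subsection{Counting Large Square Divisors}\label{sec:count}
The table gives lower bounds for the constants \eqref{eq:gamma} when $d=10$.
\begin{center}\smallskip
\begin{tabular}{c|rrr|rrr}
&\multicolumn{3}{c|}{cylinders}&\multicolumn{3}{c}{multisections}\\
$j$&$D$&$\gamma\geq$&$g\geq$&$D$&$\gamma\geq$&$g\geq$\\\hline
1&20&5.000&0.371&6&3.000&0.545\\
2&108&4.000&0.877&22&3.126&0.852\\
3&640&4.071&1.422&120&3.699&1.345\\
4&3920&4.233&1.984&840&4.306&1.957\\
5&24192&4.384&2.548&6048&4.754&2.593\\
6&147840&4.506&3.107&29568&4.766&3.033\\
7&878592&4.593&3.651&219648&5.071&3.688\\
8&4942080&4.637&4.166&1647360&5.320&4.352\\
9&24893440&4.622&4.622&12446720&5.528&5.025
\end{tabular}\smallskip
\end{center}

\begin{proof}[Proof of Theorem \ref{thm:tail}]
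The number of pairs is at most $2|\cs|+2$, and we may assume that $\cs$ is non-empty. For any fixed $\Lambda>0$, Proposition \ref{prop:tree}(4) and \eqref{eq:nested} give
\begin{equation}\label{eq:dual}
\frac{\log|\cs|}{\log N}\le\Lambda+\eps\sum_{l\in\cl}\bigl(j_l-\Lambda g(r_l,j_l)\bigr)+O(\sqrt\eps).
\end{equation}
By \eqref{eq:life}, a given type can occur in this sum only while $\eps l\le1/\gamma+O(\sqrt\eps)$.

Let $d=10$ and take $\Lambda=1.83$. From the table, the type $(1,1)$ has $j-\Lambda g\le0.003$ and $1/\gamma\le0.334$. The type $(2,2)$ has $j-\Lambda g\le0.441$ and $1/\gamma\le0.320$. All other types have $j-\Lambda g\le0.542$ and $1/\gamma\le0.271$. Up to $O(\sqrt\eps)$, the right side of \eqref{eq:dual} is therefore at most
$$1.83+0.542\cdot0.271+0.441\,(0.320-0.271)+0.003\,(0.334-0.320)<1.9986.$$

Let $7\le d\le9$, so that $j\le8$, and take $\Lambda=1.8$. For a cylinder with fixed $j$, the number $g^j$ is proportional to $(d-j+1)/(d+1)^{j+1}$, which decreases for $d\geq j$. So $g$ is at least its value for $d=10$. The number $\gamma$ is its value for $d=10$ times $((d-j+1)/(11-j))^{1/j}$. The fraction here is at least $2/3$ if $j\le2$ and at least $2/5$ in general, so $\gamma\geq2.9$. For a multisection with $j\geq3$, the number $\gamma$ is unchanged and $g$ is at least $1.1$ times its value for $d=10$. The type $(2,2)$ has $\gamma\geq2.828$ and $g\geq0.848$. Thus all these types have $j-\Lambda g\le0.502$ and $1/\gamma\le0.354$. The remaining type $(1,1)$ has $j-\Lambda g\le0.1$ and $1/\gamma=0.4$. Up to $O(\sqrt\eps)$, the right side of \eqref{eq:dual} is at most
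$$1.8+0.502\cdot0.354+0.1\,(0.4-0.354)<1.983.$$
In both cases, fixing $M$ large enough gives $|\cs|\le N^{1.999}$ for all large $N$.
\end{proof}

\begin{remark}
The argument does not extend to $d=11$. There the type of $V$ itself has $j/g=2.07\ldots$, which exceeds the trivial exponent $2$.
\end{remark}

\section{Applications to Sieves}

\subsection{Squarefree Values of Binary Forms}\label{sec:density}

\begin{proof}[Proof of Theorem \ref{thm:density}]
Let $L$ be large in terms of $F$, and let $p>L$ be prime. Suppose that $(u,v)\in R^F_p$ and that $p$ does not divide both $u$ and $v$. Then $p$ divides the value of only one irreducible factor of $F$. By Hensel's lemma, $(u,v)$ lies in one of at most $\deg F$ lattices of the form $u\equiv tv$ or $v\equiv tu$ modulo $p^2$. It follows that $\rho_F(p^2)=O(p^2)$ and that $|R^F_p\cap B_N|\ll N^2/p^2+N$. So the primes $L<p\le2N$ remove $O(N^2/L+N^2/\log N)$ points of $B_N$.

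Now let $p>2N$, and let $(u,v)\ne(0,0)$ be a point of $R^F_p\cap B_N$. Write it as $k(u',v')$ with $u',v'$ coprime. Then $p^2$ divides the value at $(u',v')$ of an irreducible factor of $F$. By Theorems \ref{thm:tail} and \ref{thm:greaves}, there are $o(N^2)$ such points for each $k\le L$. There are $O(N^2/L)$ points with $k>L$. Altogether,
$$\overline d\Bigl(\bigcup_{p>L}R^F_p\Bigr)\ll\frac1L.$$
By the Chinese Remainder Theorem, the points outside $\bigcup_{p\le L}R^F_p$ have density $\prod_{p\le L}(1-\rho_F(p^2)/p^4)$. Letting $L\to\infty$ proves the formula. If no square of a prime divides all values of $F$, then no $R^F_p$ equals $\Z^2$. The remaining claims then follow from the displayed bound and the convergence of $\sum_p\rho_F(p^2)/p^4$.
\end{proof}

\subsection{Infinite Sumsets}\label{sec:sumsets}
We return to an arbitrary \'etale $\Q$-algebra $K$, of degree $n$. For $U\subset\co_K$ put
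$$\mathcal M_U(a)=\sup_{N\geq1}\frac{|U\cap(a+B_N)|}{|B_N|}.$$

\begin{lemma}\label{lm:maximal}
There is a constant $C_K$ such that $\overline d(\{a:\mathcal M_U(a)>\eta\})\le C_K\,\overline d(U)/\eta$ for all $U$ and all $\eta>0$.
\end{lemma}

\begin{proof}
We may assume that $2^n\overline d(U)<\eta$. Let $N$ be large and $a\in B_N$. For $N'\geq N$ we have $a+B_{N'}\subset B_{2N'}$, so the radius $N'$ gives a ratio below $\eta$. The smaller radii involve only $U\cap B_{2N}$. By the Hardy--Littlewood maximal inequality, they give a ratio above $\eta$ for $O_K(|U\cap B_{2N}|/\eta)$ values of $a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sumsets}]
Let $\delta_i$ be the density of $R_i$, and put $U_L=\bigcup_{i>L}R_i$. We claim that for every $\eta>0$ and every sufficiently large $L$, the ideal $\mathfrak m=\gb_1\cdots\gb_L$ contains infinitely many $a$ with $\mathcal M_{U_L}(a)\le2\eta$.

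Take any $L$ with $C_K\overline d(U_L)/\eta<1/3$. Then take $L'>L$ with $C_K\overline d(U_{L'})/\eta<1/(3[\co_K:\mathfrak m])$. Write $U_L=U'\cup U_{L'}$, where $U'=\bigcup_{L<i\le L'}R_i$. The function $\mathcal M_{U'}$ is periodic modulo an ideal coprime to $\mathfrak m$. So the set where it exceeds $\eta$ has the same density in $\mathfrak m$ as in $\co_K$, and this is below $1/3$ by Lemma \ref{lm:maximal}. By the choice of $L'$, the set where $\mathcal M_{U_{L'}}>\eta$ also has upper density below $1/3$ in $\mathfrak m$. This proves the claim.

We can therefore choose $L_1<L_2<\cdots$ and distinct elements $a_k\in\gb_1\cdots\gb_{L_k}$ such that
$$\sum_{i>L_k}\delta_i\le2^{-k-1}\qquad\text{and}\qquad\mathcal M_{U_{L_k}}(a_k)\le2^{-k}.$$
Let $A=\{a_1,a_2,\dots\}$. Since $R_i-a_k=R_i$ for $i\le L_k$, we have
$$-A+R_i=R_i\cup\bigcup_{k:L_k<i}(R_i-a_k).$$
This set equals $R_i$ if $i\le L_1$, and has density at most $(k+1)2^{-k-1}<1$ if $L_k<i\le L_{k+1}$. The sum of all these densities is at most $\sum_i\delta_i+\sum_k2^{-k-1}$. So $-A+R$ is an Erd\H{o}s sieve. For every $k_0$,
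$$\bigcup_{i>L}(-A+R_i)\subset U_L\cup\bigcup_{k\le k_0}(U_L-a_k)\cup\bigcup_{k>k_0}(U_{L_k}-a_k).$$
The last union occupies a proportion at most $2^{-k_0}$ of every $B_N$. So the left side has upper density at most $(k_0+1)\overline d(U_L)+2^{-k_0}$. Letting $L\to\infty$ and then $k_0\to\infty$ shows that $-A+R$ has strong light tails. The set $B=\cf_{-A+R}$ has positive density by Theorem \ref{thm:araujo}, and $A+B\subset\cf_R$.
\end{proof}

Theorems \ref{thm:density}, \ref{thm:sumsets} and \ref{thm:araujo} combine to give the following description of the squarefree values.

\begin{corollary}
Let $F$ be as in Theorem \ref{thm:density}, with no square of a prime dividing all its values. Let $\Sigma_F$ be the set of points of $\Z^2$ at which $F$ is squarefree. Then $\Sigma_F$ is generic for the Mirsky measure of $R^F$. If $A$ is finite and $-A+R^F_p\ne\Z^2$ for all $p$, then a positive proportion of the translates of $A$ lie in $\Sigma_F$. Moreover, $\Sigma_F$ contains the sum of an infinite set and a set of positive density.
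\end{corollary}

\end{document}
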